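\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rank}{\operatorname{rank}}

\title{Asymptotic eigenvalue distribution of matrices\\ under random perturbations of low rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study matrices $X_N=A_N+\delta_N\sum_{i=1}^{r_N}u_iv_i^T$, where $A_N$ is an arbitrary bounded sequence of complex $N\times N$ matrices and the vectors $\sqrt N u_i,\sqrt N v_i$ have i.i.d.\ non-degenerate entries, possibly discrete. For every rank $r_N=o(N)$ and every coupling $\delta_N\in(0,1]$, however small, we prove that the eigenvalue distribution of $X_N$ is almost surely asymptotic to a deterministic measure. This measure is given explicitly by the singular values of $A_N-z$ and does not depend on the law $\xi$ of the entries. Finite variance is enough. When the rank is bounded, $\E\log(1+|\xi|)<\infty$ is enough. Neither this logarithmic condition nor the condition $r_N=o(N)$ can be weakened.

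We give two applications. The first is a version of \'Sniady's theorem on convergence to the Brown measure in which the noise has rank $o(N)$. The second is the limiting spectrum of a banded Toeplitz matrix under noise of any rank $o(N)$ and of size $e^{-\gamma N}$.
\end{abstract}

\section{Introduction}

This paper is about the effect of a random perturbation of low rank on the eigenvalues of a large matrix.

\medskip

For Hermitian matrices there is no effect at the global scale: by interlacing, a Hermitian perturbation of rank $o(N)$ does not change the limiting eigenvalue distribution. For non-normal matrices a perturbation of rank one can move every eigenvalue. The nilpotent Jordan block $J_N$ has spectrum $\{0\}$, and placing $\delta$ in its lower left corner sends the eigenvalues to the $N$th roots of $\delta$. Reichel and Trefethen \cite{RT} studied this instability for Toeplitz matrices by means of pseudospectra.

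\medskip

Noise of full rank has received a great deal of attention. \'Sniady \cite{Sn} proved that if $A_N$ converges in $*$-moments, then after adding a suitable vanishing multiple of a Gaussian matrix, the eigenvalue distribution converges to the Brown measure of the limit. Polynomially small noise was treated by Guionnet, Wood and Zeitouni \cite{GWZ} and by Wood \cite{Wo}. For Toeplitz matrices see \cite{BPZ1,BPZ2,OW,SV} and the survey \cite{Ba}.

\medskip

The results closest to ours are those of Basak, Paquette and Zeitouni \cite{BPZ1} and of Vogel and Zeitouni \cite{VZ}. They express the logarithmic potential of a general matrix plus polynomially small noise through the singular values of the unperturbed matrix. In \cite{BPZ1} the noise is a Gaussian matrix. In \cite{VZ} it is any matrix $G$ of polynomial size such that the least singular value of $M+G$ has a polynomial lower bound, with high probability, for every deterministic $M$ of polynomial size. Noise of rank less than $N$ never has this property, as one sees by taking $M=0$.

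\medskip

For perturbations of low rank, the results we know of concern special matrices. There is work on the Jordan block \cite{DH}, on banded Toeplitz matrices perturbed in one entry or in the corners \cite{BES,BPZ2,OW}, and on outliers of large random matrices (for example \cite{Tao}). To our knowledge, the eigenvalue distribution of a general matrix under a random perturbation of low rank was not known, even for Gaussian noise of rank one.

\medskip

We solve this problem for all ranks $o(N)$. Let $A_N$ be any $N\times N$ matrices with $\sup_N\|A_N\|<\infty$, and let
\begin{equation}\label{E:model}
X_N=A_N+\delta_N\sum_{i=1}^{r_N}u_iv_i^T,\qquad 0<\delta_N\le 1,
\end{equation}
where the entries of the vectors $\sqrt Nu_i,\sqrt Nv_i$ are independent copies of a complex random variable $\xi$. We always assume that $\xi$ is \emph{non-degenerate}, meaning not almost surely constant. Write $s_1\le\dots\le s_N$ for singular values, and put
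\begin{equation}\label{E:VN}
V_N(z)=\frac1N\sum_{j\le r_N}\log\max\{s_j(A_N-z),\delta_N\}+\frac1N\sum_{j>r_N}\log s_j(A_N-z).
\end{equation}
This function is subharmonic, and $\nu_N=\frac1{2\pi}\Delta V_N$ is a probability measure.

\medskip

Our main result, Theorem \ref{T:main}, says that if $r_N=o(N)$ and $\E|\xi|^2<\infty$, then the eigenvalue distribution $\mu_N$ of $X_N$ satisfies
$$
\mu_N-\nu_N\to0\qquad\text{almost surely.}
$$
No structure is required of $A_N$, no density is required of $\xi$, and there is no lower bound on $\delta_N$. Up to an error $o(1)$, $V_N(z)$ is the largest value of $\frac1N\log|\det(A_N+E-z)|$ over all $E$ of rank at most $r_N$ and norm at most $\delta_N$. So the theorem says that one random perturbation is asymptotically extremal at almost all points $z$ at once. Theorem \ref{T:quant} is a quantitative version which also applies on small scales.

\medskip

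When $r_N$ is bounded, we obtain almost sure convergence under the condition
\begin{equation}\label{E:log}
\E\log(1+|\xi|)<\infty,
\end{equation}
and convergence in probability under the condition
\begin{equation}\label{E:tail}
\PP(|\xi|>e^t)=o(1/t)\qquad\text{as }t\to\infty.
\end{equation}
These are the conditions found for zeros of random polynomials by Ibragimov and Zaporozhets \cite{IZ} and by Bloom and Dauvergne \cite{BD}, respectively. In Theorem \ref{T:necessity} we show that each is necessary, already for the Jordan block. The assumption $r_N=o(N)$ cannot be relaxed either (Remark \ref{R:rank}).

\medskip

Two special cases are worked out in Section \ref{S:special}. Corollary \ref{C:brown} shows that \'Sniady's theorem holds with noise of rank $o(N)$. It also identifies the rank that is needed: a random perturbation of rank $r_N$ produces the Brown measure exactly when some bounded perturbation of that rank does. Corollary \ref{C:toeplitz} computes the limit for banded Toeplitz matrices when $\delta_N=e^{-\gamma N+o(N)}$. For large rank the limits interpolate, as $\gamma$ grows, between the measure on the symbol curve found in \cite{BPZ2,SV} and the unperturbed limit on the set of Schmidt and Spitzer \cite{SS}.

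\medskip

The proofs compare $\frac1N\log|\det(X_N-z)|$ with $V_N(z)$. The upper bound is linear algebra. For the lower bound we add the matrices $u_iv_i^T$ one at a time and follow a truncated product of singular values, a device used by Sah, Sahasrabudhe and Sawhney \cite{SSS} for sparse random matrices. All but the last $O(\log N)$ steps need only a standard estimate for projections of a random vector.

\medskip

The last steps are the difficult ones. They need a small ball estimate for $\sum_j\xi_jx_j$, where $x$ is an approximate null vector of a matrix about which we know nothing. For discrete $\xi$ no such estimate holds at every $z$, since $x$ may be sparse; see \cite{JSS} for this obstruction in the case of full rank. We therefore prove it only outside a set of $z$ of small area, by showing that the coefficients $x_j$ are well separated there. This was done in \cite{BD} for explicit coefficients $x_j=f_jz^j$. Our main new ingredient, Theorem \ref{T:spread}, applies to every matrix. Its proof shows that a vector with additive structure lies close to one of a small number of subspaces of low dimension, and that such a subspace can contain approximate eigenvectors only for $z$ near a few points.

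\medskip

\noindent\textbf{Remaining questions.}\qquad We do not know the weakest moment condition when $r_N\to\infty$, and we do not expect the term $\log^4N$ in Theorem \ref{T:quant} to be optimal.

\section{Preliminaries}

We collect the facts from potential theory and linear algebra that will be used. We write $\mathfrak m$ for area in $\C$, $\D_R$ for the disk $\{|z|\le R\}$, $|x|$ for the Euclidean norm of a vector, and $\|M\|$ for the operator norm.

\medskip

The potential of a compactly supported probability measure $\nu$ is $U^\nu(z)=\int\log|z-w|\,d\nu(w)$, and $\nu=\frac1{2\pi}\Delta U^\nu$ (see \cite{Ra}). The following lemma is standard. It comes from the local square integrability of $\log|z|$.

\begin{lemma}\label{L:pot}
Let $\nu_N$ be probability measures supported in a fixed compact set. The functions $U^{\nu_N}$ are bounded in $L^2_{loc}(\C)$. The $\nu_N$ converge weakly to $\nu$ if and only if $U^{\nu_N}\to U^\nu$ in $L^1_{loc}(\C)$. If $U^{\nu_N}\to V$ almost everywhere, then $\nu_N\to\frac1{2\pi}\Delta V$ weakly.
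\end{lemma}

Let $M$ be an $N\times N$ matrix. We use two properties of its singular values. First,
\begin{equation}\label{E:wedge}
\prod_{j>i}s_j(M)=\|{\wedge}^{N-i}M\|=\max|\det(Y^*MW)|,
\end{equation}
where $Y,W$ range over the $N\times(N-i)$ matrices with orthonormal columns. Second, they interlace: $s_j(M+E)\le s_{j+k}(M)$ whenever $\rank E\le k$.

\medskip

Fix $\delta\in(0,1]$. For $0\le i,k\le N$, define
$$
L_i(M)=i\log\delta+\sum_{j>i}\log s_j(M),\qquad \Psi_k(M)=\max_{0\le i\le k}L_i(M).
$$
Thus $\Psi_0(M)=\log|\det M|$, and
\begin{equation}\label{E:Psi}
\Psi_k(M)=\sum_{j\le k}\log\max\{s_j(M),\delta\}+\sum_{j>k}\log s_j(M).
\end{equation}
The next lemma describes how these quantities change under a perturbation of rank one.

\begin{lemma}\label{L:step}
Let $M'=M+\delta uv^T$ with $u,v\in\C^N$, and let $1\le k\le N$.
\begin{enumerate}[nosep,label=(\roman*)]
\item $\Psi_{k-1}(M')\le\Psi_k(M)+\log(1+|u||v|)$.
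\item If $M$ and $M'$ are invertible, then $\Psi_k(M)-\Psi_{k-1}(M')\le\Psi_1(M)-\Psi_0(M')$.
\item If $k\ge2$, there are orthogonal projections $P_k,Q_k$ of rank at least $\lfloor k/2\rfloor$, depending only on $M$ and $k$, such that
$$L_{k-1}(M')\ge L_k(M)+\log(|P_ku|\,|Q_kv|).$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $Y,W$ as in \eqref{E:wedge} and $T=Y^*MW$, we have
\begin{equation}\label{E:adj}
\det(Y^*M'W)=\det T+\delta\,v^TW\operatorname{adj}(T)Y^*u.
\end{equation}
The norm of $\operatorname{adj}(T)$ is the product of all singular values of $T$ but the least, so it is at most $\prod_{j>i+1}s_j(M)$. Hence $e^{L_i(M')}\le e^{L_i(M)}+|u||v|e^{L_{i+1}(M)}$ for $i<N$. This gives (i).

\medskip

For (ii), use \eqref{E:Psi} and $s_j(M')\le s_{j+1}(M)$:
$$
\Psi_{k-1}(M')-\Psi_0(M')=\sum_{j=1}^{k-1}\log^+\frac{\delta}{s_j(M')}\ge\sum_{j=2}^{k}\log^+\frac{\delta}{s_j(M)}=\Psi_k(M)-\Psi_1(M).
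$$

For (iii), take orthonormal bases with $Mx_j=s_j(M)y_j$. Let $P_k$ project onto the span of the $y_j$ with $j\le k$ even, and let $Q_k$ project onto the span of the $\bar x_j$ with $j\le k$ odd. Choose unit vectors $y$ in the range of $P_k$ and $\bar x$ in the range of $Q_k$ with $|y^*u|=|P_ku|$ and $|v^Tx|=|Q_kv|$. Put
$$Y=(y,y_{k+1},\dots,y_N),\qquad W=(x,x_{k+1},\dots,x_N).$$
By the choice of parities $y^*Mx=0$, so $T=\operatorname{diag}(0,s_{k+1}(M),\dots,s_N(M))$. Then \eqref{E:adj} gives
$$|\det(Y^*M'W)|=\delta\,|P_ku|\,|Q_kv|\prod_{j>k}s_j(M),$$
and (iii) follows from \eqref{E:wedge}.
\end{proof}

\begin{remark}
Suppose that $\rank E\le r$. Applying (i) to each term in the singular value decomposition of $E$ shows that
\begin{equation}\label{E:extremal}
\log|\det(M+E)|\le\Psi_r(M)+r\log(1+\|E\|/\delta).
\end{equation}
On the other hand, $E=\delta\sum_{j\le r}y_jx_j^*$ satisfies $\log|\det(M+E)|\ge\Psi_r(M)$. This is the extremal property mentioned in the introduction.
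\end{remark}

\section{Construction of random perturbations}

Let $\{\xi_{ij},\xi'_{ij}:i,j\ge1\}$ be independent copies of a non-degenerate complex random variable $\xi$, defined on a probability space $(\Omega,\PP)$. For each $N$ put
$$
u_i=N^{-1/2}(\xi_{i1},\dots,\xi_{iN})^T,\qquad v_i=N^{-1/2}(\xi'_{i1},\dots,\xi'_{iN})^T.
$$
Given a deterministic matrix $A_N$, an integer $1\le r_N\le N$ and $\delta_N\in(0,1]$, define $X_N$ by \eqref{E:model}. Let $\lambda_1,\dots,\lambda_N$ be its eigenvalues, and let $\mu_N$ give mass $1/N$ to each of them.

\medskip

The function \eqref{E:VN} is $V_N(z)=\frac1N\Psi_{r_N}(A_N-z)$, computed with $\delta=\delta_N$. By \eqref{E:wedge}, each $L_i(A_N-z)$ is the logarithm of the norm of a holomorphic matrix function, so $V_N$ is subharmonic. Outside the pseudospectrum
$$\{z:s_1(A_N-z)\le\delta_N\}\subset\D_{\|A_N\|+1}$$
it equals $\frac1N\log|\det(A_N-z)|$, which is harmonic there and is $\log|z|+o(1)$ at infinity. Therefore
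$$\nu_N:=\frac1{2\pi}\Delta V_N$$
is a probability measure supported in the pseudospectrum, and $V_N=U^{\nu_N}$.

\begin{example}\label{Ex:jordan}
If $r_N=1$, then off the spectrum of $A_N$,
$$V_N(z)=\frac1N\log|\det(A_N-z)|+\frac1N\log^+\big(\delta_N\|(A_N-z)^{-1}\|\big).$$
Let $A_N=J_N$, the matrix with ones just above the diagonal and zeros elsewhere, and let $\delta_N=1$. The norm of $(J_N-z)^{-1}$ lies between $|z|^{-N}$ and $N|z|^{-N}$ for $0<|z|<1$, and is at most $N$ for $|z|\ge1$. So $V_N\to\log^+|z|$, and $\nu_N$ tends to the uniform probability measure $\sigma$ on the unit circle.
\end{example}

Let $\tilde\xi$ be the difference of two independent copies of $\xi$. By non-degeneracy we can fix $b\in(0,1)$ with
$$p_0:=\PP(b\le|\tilde\xi|\le1/b)>0.$$
The constants in the next two sections depend on $\xi$ only through $b$ and $p_0$.

\section{Small ball estimates}

In this section $\xi_1,\dots,\xi_N$ are independent copies of $\xi$. The first estimate is a form of the distance lemma of Tao and Vu \cite{TV1}. We include the proof because we assume no moments.

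\begin{lemma}\label{L:proj}
There are $c,C>0$ such that every orthogonal projection $P$ of rank $k$ on $\C^N$ satisfies
$$\PP\big(|P(\xi_1,\dots,\xi_N)^T|\le c\sqrt k\big)\le Ce^{-ck}.$$
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Let $\tilde\xi_j$ be independent copies of $\tilde\xi$, let $\varepsilon_j$ be independent uniform signs, and put $F=|\sum_j\varepsilon_j\tilde\xi_jPe_j|$. By symmetrization, the square of the probability in question is at most $\PP(F\le2c\sqrt k)$.

Let $I=\{j:b\le|\tilde\xi_j|\le1/b\}$. The numbers $|Pe_j|^2$ lie in $[0,1]$ and sum to $k$. By Chernoff's bound, $\sum_{j\in I}|Pe_j|^2\ge p_0k/2$ except with probability $e^{-p_0k/8}$. Condition on values of the $\tilde\xi_j$ for which this holds, and on the signs $\varepsilon_j$ with $j\notin I$. Then $F$ is a convex $(1/b)$-Lipschitz function of the other signs, and $\E F^2\ge b^2p_0k/2$. If $F_0$ is a median of $F$, Talagrand's inequality (\cite{Ta}, Theorem 6.6) gives
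$$\PP(|F-F_0|\ge t)\le4e^{-b^2t^2/16}.$$
Hence $F_0\ge(\E F^2)^{1/2}-8/b\ge b\sqrt{p_0k}/2$. Taking $t=b\sqrt{p_0k}/4$ completes the proof.
\end{proof}

For a single linear form, a bound of this strength requires information about the coefficients. Let $K\ge1$ be an integer and $\eta>0$. We call a nonzero vector $x\in\C^N$ \emph{$(K,\eta)$-spread} if there is a set $S$ of $K$ indices such that
\begin{equation}\label{E:spread}
\Big|\sum_{j\in S}\varepsilon_jx_j\Big|>\eta|x|\qquad\text{for every nonzero }\varepsilon\in\{-1,0,1\}^S.
\end{equation}
Multiplying $x$ by a nonzero scalar does not affect this property. The next lemma is proved by the Fourier method of Hal\'asz \cite{Ha}, with a comparison to lazy random signs as in \cite{TV2}.

\begin{lemma}\label{L:ball}
If $x$ is $(K,\eta)$-spread, then for every $w\in\C$,
$$\PP\Big(\Big|\sum_{j=1}^N\xi_jx_j-w\Big|\le\frac{b\eta|x|}4\Big)\le4e^{-p_0K/4}.$$
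\end{lemma}

\begin{proof}
Let $g(z)=(1-|\operatorname{Re}z|)^+(1-|\operatorname{Im}z|)^+$. Then $g\ge1/4$ on $\D_{1/2}$ and $g=0$ outside $\D_2$. Moreover $g(z)=\E e^{i\langle\Theta,z\rangle}$, where $\Theta\in\mathbb R^2=\C$ has independent coordinates with the Fej\'er density. Put $\tau=b\eta|x|/2$ and $\phi_j(\theta)=\E e^{i\langle\theta,\xi x_j/\tau\rangle}$. The probability in question is at most
$$4\,\E\,g\Big(\frac{\sum_j\xi_jx_j-w}\tau\Big)\le4\,\E\prod_{j\in S}|\phi_j(\Theta)|.$$
Let $\hat\xi$ have the law of $\tilde\xi$ conditioned on $b\le|\tilde\xi|\le1/b$. Since $|\phi_j(\theta)|^2=\E\cos\langle\theta,\tilde\xi x_j/\tau\rangle$ and $t\le e^{-(1-t^2)/2}$, we have
$$|\phi_j(\theta)|\le\exp\Big(-\frac{p_0}2\,\E\big[1-\cos\langle\theta,\hat\xi x_j/\tau\rangle\big]\Big).$$
Multiply over $j\in S$, apply Jensen's inequality, and use $e^{-y}\le1-y/2$ on $[0,1]$. This gives
$$
\prod_{j\in S}|\phi_j(\theta)|\le\E\prod_{j\in S}\Big(1-\frac{p_0}4+\frac{p_0}4\cos\langle\theta,\hat\xi x_j/\tau\rangle\Big)
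=\E\exp\Big(i\Big\langle\theta,\frac{\hat\xi}\tau\sum_{j\in S}\varepsilon_jx_j\Big\rangle\Big),
$$
where the $\varepsilon_j$ are independent, equal to $1$ or $-1$ with probability $p_0/8$ each, and equal to $0$ otherwise. Averaging the right side over $\theta=\Theta$ gives $\E\,g(\hat\xi\tau^{-1}\sum_{j\in S}\varepsilon_jx_j)$. By \eqref{E:spread} the argument of $g$ has modulus greater than $2$ unless $\varepsilon=0$. So this expectation equals $(1-p_0/4)^K$.
\end{proof}

We now show that approximate eigenvectors are spread for most $z$. We need the following form of Warren's bound on sign patterns.

\begin{theorem}[see \cite{Ma}, Theorem 6.2.1]\label{T:signs}
Let $f_1,\dots,f_n$, $n\ge2$, be real polynomials on $\mathbb R^2$ of degree at most $d$. Then the vector $(\operatorname{sign}f_1,\dots,\operatorname{sign}f_n)\in\{-1,0,1\}^n$ takes at most $(25dn)^2$ values.
\end{theorem}

For integers $r\ge1$ and $8\le K\le N$ and a real number $H\ge1$, set
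\begin{equation}\label{E:eta}
\eta=H^{-\min(r,K)-1}N^{-3K^2}.
\end{equation}

\begin{theorem}\label{T:spread}
Let $R\ge1$, let $N$ be large in terms of $R$, and let $\eta$ be as in \eqref{E:eta}. Let $X=A+E$ be an $N\times N$ matrix with $\|A\|\le R$, $\|E\|\le H$ and $\rank E\le r$. Let $x:\C\to\C^N$ be a polynomial map of degree at most $N$. Let $Z$ be the set of $z\in\D_R$ such that
$$x(z)\ne0,\qquad|(X-z)x(z)|\le\eta|x(z)|,\qquad x(z)\text{ is not $(K,\eta)$-spread}.$$
Then $\mathfrak m(Z)\le N^{-K}$.
\end{theorem}

\begin{proof}
There are at most $(2N+1)^K\le N^{2K}$ vectors $\varepsilon\in\{-1,0,1\}^N$ with at most $K$ nonzero entries. For each of them,
$$\Big|\sum_j\varepsilon_jx_j(z)\Big|^2-\eta^2|x(z)|^2$$
is a real polynomial of degree at most $2N$ in $(\operatorname{Re}z,\operatorname{Im}z)$. By Theorem \ref{T:signs}, the signs of these polynomials divide $Z$ into at most $2500N^{4K+2}$ classes. Fix one class. For $|S|\le K$, whether $x=x(z)$ satisfies \eqref{E:spread} does not depend on the point $z$ of the class.

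\medskip

Choose $S$ maximal subject to \eqref{E:spread}, and put $k=|S|$. We have $k<K$ because $x$ is not spread, and $k\ge1$ because $\eta<N^{-1/2}$. If $i\notin S$, then \eqref{E:spread} fails for $S\cup\{i\}$, and the offending $\varepsilon$ has $\varepsilon_i\neq0$. So there are $W_{ij}\in\{-1,0,1\}$, the same for all $z$ in the class, with
$$\Big|x_i-\sum_{j\in S}W_{ij}x_j\Big|\le\eta|x|.$$
Complete $W$ to an $N\times k$ matrix by letting its rows in $S$ form the identity. Write $x_S$ for the restriction of $x$ to $S$. Then $\|W\|\le N$ and
$$|x-Wx_S|\le\sqrt N\eta|x|\le|x|/2,\qquad\text{so}\qquad|x|\le2N|x_S|.$$

Let $Y$ be the $k\times k$ matrix formed by the rows of $XW$ in $S$. It depends only on the class. We have
$$(Y-z)x_S=\big((X-z)x\big)_S-\big(X(x-Wx_S)\big)_S,$$
and therefore
$$s_1(Y-z)\le2N\eta\big(1+(R+H)\sqrt N\big)\le6N^2RH\eta.$$
Also, $Y-z$ is the sum of a matrix of norm at most $2NR$ and a matrix of rank at most $r$ and norm at most $NH$. So all its singular values are at most $3NRH$, and at most $\min(r,K)$ of them exceed $2NR$. It follows that
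$$|\det(Y-z)|\le(6N^2R)^kH^{\min(r,K)+1}\eta\le\big(6N^{2-3K}R\big)^k.$$
Thus every point of the class is within distance $6N^{2-3K}R$ of one of the $k$ eigenvalues of $Y$. Summing over the classes,
$$\mathfrak m(Z)\le2500N^{4K+2}\cdot36\pi KR^2N^{4-6K}\le N^{8-2K}\le N^{-K}.\qedhere$$
\end{proof}

\section{Eigenvalues of random perturbations}

We first prove a lower bound for the determinant after one perturbation of rank one. In this section $c$ and $C$ denote positive constants which may change from line to line.

\begin{lemma}\label{L:rankone}
Let $R\ge1$, let $N$ be large in terms of $R$ and $\xi$, and let $\eta$ be as in \eqref{E:eta}. Let $A,E$ be deterministic with $\|A\|\le R$, $\|E\|\le H/2$ and $\rank E<r$. Let $(u,v)$ have the law of $(u_1,v_1)$, let $\delta\in(0,1]$, and put
$$M=A+E-z,\qquad M'=M+\delta uv^T.$$
Then the set of $(\omega,z)\in\Omega\times\D_R$ at which
$$|u|^2+|v|^2\le H\qquad\text{and}\qquad\Psi_0(M')<\Psi_1(M)-4\log(1/\eta)$$
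has $\PP\times\mathfrak m$ measure at most $Ce^{-cK}$. The constants depend only on $\xi$ and $R$.
\end{lemma}

\begin{proof}
Discard the finitely many $z$ at which $M$ is singular. Put
$$G=M^{-1},\qquad y=G^Tv,\qquad w=1+\delta y^Tu.$$
Then $\det M'=w\det M$ and $e^{\Psi_1(M)}=|\det M|\max(1,\delta\|G\|)$. So it is enough to show that each of the inequalities
\begin{align}
\max(1,\delta|y|)&\ge\eta^2\max(1,\delta\|G\|),\label{E:first}\\
|w|&\ge\eta^2\max(1,\delta|y|)\label{E:second}
\end{align}
holds on $\{|u|^2+|v|^2\le H\}\times\D_R$ outside a set of measure $Ce^{-cK}$. We will use repeatedly that $\eta\le H^{-2}N^{-3K^2}$.

\medskip

Inequality \eqref{E:first} is trivial if $\delta\|G\|\le\eta^{-2}$. Otherwise there is an index $l$, depending only on $z$, with $|Ge_l|\ge\|G\|/\sqrt N\ge1/\eta$. The vector $x=\operatorname{adj}(M)e_l$ is a nonzero multiple of $Ge_l$, so $|Mx|\le\eta|x|$. Apply Theorem \ref{T:spread} to $A+E$ and to each of the $N$ polynomial maps $z\mapsto\operatorname{adj}(M)e_l$. It shows that $Ge_l$ is $(K,\eta)$-spread unless $z$ lies in a set of area at most $N^{1-K}$. When it is spread, Lemma \ref{L:ball} shows that except with probability $4e^{-p_0K/4}$,
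$$|y|\ge|v^TGe_l|\ge\frac{b\eta|Ge_l|}{4\sqrt N}\ge\frac{b\eta\|G\|}{4N}\ge\eta^2\|G\|.$$
This gives \eqref{E:first}.

\medskip

For \eqref{E:second}, fix $v$. Suppose that $|u|^2+|v|^2\le H$ and that \eqref{E:second} fails at $(u,z)$. Then $\delta|y|\ge1/(2\sqrt H)$, since otherwise $|w|\ge1/2$ and \eqref{E:second} would hold. Hence $y\ne0$ and
\begin{equation}\label{E:wsmall}
|w|<2\sqrt H\eta^2\delta|y|.
\end{equation}
We separate two cases.

\medskip

Suppose first that $y$ is $(K,\eta)$-spread, which is a condition on $z$ alone. By \eqref{E:wsmall}, the sum $\sum_j(\sqrt Nu)_j\,y_j$ is within distance $2\sqrt{NH}\eta^2|y|\le b\eta|y|/4$ of $-\sqrt N/\delta$. For each fixed $z$, this has probability at most $4e^{-p_0K/4}$ by Lemma \ref{L:ball}.

\medskip

Suppose next that $y$ is not spread. We have $(M')^Ty=wv$, so \eqref{E:wsmall} gives
$$|(M')^Ty|\le2H\eta^2|y|\le\eta|y|.$$
Now fix $u$ rather than $z$, and apply Theorem \ref{T:spread} to the perturbed matrix $(A+E+\delta uv^T)^T$ and the polynomial map $z\mapsto\operatorname{adj}(M)^Tv=(\det M)y$. This is allowed because $E+\delta uv^T$ has norm at most $H$ and rank at most $r$. We find that $z$ lies in a set of area at most $N^{-K}$.

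\medskip

Fubini's theorem, applied in the appropriate order in each case, completes the proof.
\end{proof}

We can now compare the eigenvalues of $X_N$ with $\nu_N$ for arbitrary rank.

\begin{theorem}\label{T:quant}
Let $\xi$ be non-degenerate and let $R,D\ge1$. There is $C=C(\xi,R,D)$ such that the following holds whenever $N\ge C$, $\|A_N\|\le R$, $1\le r=r_N\le N$, $\delta_N\in(0,1]$ and $B\ge2$. Put
$$
\mathcal G=\Big\{\sum_{i=1}^r(|u_i|^2+|v_i|^2)\le Br\Big\},\qquad
\Lambda=r\log\frac{BN}r+\min(r,\log N)^2\log B+\log^4N.
$$
On the event $\mathcal G$, outside an event of probability at most $N^{-D}$, every $C^2$ function $\varphi$ supported in $\D_R$ satisfies
$$
\Big|\sum_{j=1}^N\varphi(\lambda_j)-N\int\varphi\,d\nu_N\Big|\le C\Lambda\|\Delta\varphi\|_{L^1}+N^{-D}\|\Delta\varphi\|_{L^\infty}.
$$
\end{theorem}

\begin{proof}
Write $\delta=\delta_N$. Put $H=Br$ and $K=\lceil C_1\log N\rceil$, with $C_1$ to be chosen, and define $\eta$ by \eqref{E:eta}. For $0\le k\le r$, let
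$$M_k=A_N-z+\delta\sum_{k<i\le r}u_iv_i^T.$$
Then $M_{k-1}=M_k+\delta u_kv_k^T$, and $M_k$ is independent of $(u_k,v_k)$. For each $\omega$, all these matrices are invertible for all but finitely many $z$. Put $d_k=\Psi_k(M_k)-\Psi_{k-1}(M_{k-1})$, so that
$$f(z):=NV_N(z)-\log|\det(X_N-z)|=\sum_{k=1}^rd_k.$$
The quantity to be estimated is $\frac1{2\pi}|\int f\Delta\varphi\,d\mathfrak m|$.

\medskip

Let $\ell_k=\log(1+|u_k||v_k|)$. On $\mathcal G$, concavity gives $\sum_k\ell_k\le r\log(1+B/2)\le r\log B$. By Lemma \ref{L:step}(i) we have $d_k\ge-\ell_k$. So on $\mathcal G$,
\begin{equation}\label{E:flower}
f\ge-r\log B\ge-\Lambda.
\end{equation}

We turn to upper bounds for $d_k$. First let $k>K$. Fix $z$ and condition on $M_k$. Lemma \ref{L:step}(iii), applied to $M_k$ with the indices $k$ and $k-1$, provides four projections of rank at least $k/3$. By Lemma \ref{L:proj}, except with probability $Ce^{-ck}$,
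$$\max\{L_k(M_k),L_{k-1}(M_k)\}\le\Psi_{k-1}(M_{k-1})+\log(CN/k).$$
Lemma \ref{L:step}(i), applied to $M_k=M_{k-1}-\delta u_kv_k^T$, gives $\Psi_{k-2}(M_k)\le\Psi_{k-1}(M_{k-1})+\ell_k$. Since $\Psi_k=\max\{L_k,L_{k-1},\Psi_{k-2}\}$, we conclude that
\begin{equation}\label{E:large}
d_k\le\ell_k+\log(CN/k)
\end{equation}
outside a subset of $\Omega\times\D_R$ of measure $Ce^{-cK}$.

\medskip

Now let $k\le K$. On $\mathcal G$, the matrix $E=\delta\sum_{k<i\le r}u_iv_i^T$ has norm at most $H/2$, and $|u_k|^2+|v_k|^2\le H$. Condition on $E$ and apply Lemma \ref{L:step}(ii) and Lemma \ref{L:rankone}. They give
\begin{equation}\label{E:small}
d_k\le4\log(1/\eta)=4(\min(r,K)+1)\log(Br)+12K^2\log N
\end{equation}
on $\mathcal G\times\D_R$, outside a set of measure $Ce^{-cK}$.

\medskip

Sum \eqref{E:large} and \eqref{E:small}, using $\sum_{k\le r}\log(CN/k)\le r\log(eCN/r)$. We obtain $f\le C\Lambda$ on $\mathcal G\times\D_R$ outside a set of measure $CNe^{-cK}$. Choose $C_1$ so that this measure is at most $N^{-3D-4}$. By Markov's inequality, on $\mathcal G$ and outside an event of probability $N^{-D}$, the set $Z=\{z\in\D_R:f(z)>C\Lambda\}$ has area at most $N^{-2D-4}$. On all of $\D_R$,
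$$f(z)\le N\log(2R)+\sum_{j=1}^N\log^+\frac1{|z-\lambda_j|}.$$
By the Cauchy--Schwarz inequality, $\int_Zf\,d\mathfrak m\le CN\,\mathfrak m(Z)^{1/2}\le N^{-D}$. By \eqref{E:flower}, $|f|\le C\Lambda$ almost everywhere on $\D_R\setminus Z$. The theorem follows.
\end{proof}

\section{Almost sure convergence and convergence in probability}

We write $\mu_N-\nu_N\to0$ if $\int\varphi\,d\mu_N-\int\varphi\,d\nu_N\to0$ for every bounded continuous $\varphi$.

\begin{theorem}\label{T:main}
Let $A_N$ be complex $N\times N$ matrices with $\sup_N\|A_N\|<\infty$, let $\delta_N\in(0,1]$ be arbitrary, and let $\xi$ be non-degenerate.
\begin{enumerate}[nosep,label=(\roman*)]
\item If $r_N=o(N)$ and $\E|\xi|^2<\infty$, then $\mu_N-\nu_N\to0$ almost surely.
\item If $r_N$ is bounded and \eqref{E:log} holds, then $\mu_N-\nu_N\to0$ almost surely.
\item If $r_N$ is bounded and \eqref{E:tail} holds, then $\mu_N-\nu_N\to0$ in probability.
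\end{enumerate}
\end{theorem}

\begin{proof}
Both $\mu_N$ and $\nu_N$ are probability measures, and the $\nu_N$ are supported in a fixed disk. So it is enough to treat $C^2$ functions $\varphi$ supported in $\D_R$, for each large integer $R$. Apply Theorem \ref{T:quant} with $D=2$. For any deterministic choice of $B=B_N$, the Borel--Cantelli lemma shows that almost surely only finitely many of the exceptional events occur.

\medskip

For (i), let $C_0=2\E|\xi|^2+2$. By the strong law of large numbers, almost surely
$$\sum_{i,j\le N}(|\xi_{ij}|^2+|\xi'_{ij}|^2)\le C_0N^2$$
for all large $N$. Then $\mathcal G$ holds with $B=C_0N/r_N$, and for this $B$,
$$\Lambda=r_N\log(C_0N^2/r_N^2)+O(\log^4N)=o(N).$$

For (ii) and (iii), suppose that $r_N\le r$. Fix $\epsilon>0$ and take $B=2e^{2\epsilon N}$, so that $\Lambda\le4r^2\epsilon N+o(N)$. The event $\mathcal G$ holds as soon as $|\xi_{ij}|,|\xi'_{ij}|\le e^{\epsilon N}$ for all $i\le r$ and $j\le N$. Under \eqref{E:tail}, this has probability tending to one by a union bound. Under \eqref{E:log} we have $\sum_j\PP(|\xi|>e^{\epsilon j})<\infty$, so almost surely it holds for all large $N$. The constant in Theorem \ref{T:quant} does not depend on $\epsilon$, and we let $\epsilon\to0$ along a sequence.
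\end{proof}

\begin{remark}\label{R:rank}
The conclusion fails for ranks proportional to $N$. Take $A_N=0$, $\delta_N=1$, and $\xi$ uniform on $\{-\frac12,\frac12\}$. Then $\nu_N$ gives mass $r_N/N$ to the unit circle. But
$$\E\sum_j|\lambda_j|^2\le\E\operatorname{tr}X_N^*X_N=r_N/16,$$
so $\E\mu_N\{|z|\ge\frac12\}\le r_N/(4N)$. Thus $\mu_N-\nu_N\to0$ forces $r_N=o(N)$.
\end{remark}

We next show that the tail conditions in (ii) and (iii) cannot be weakened. As in the necessity proofs for random polynomials in \cite{BD,IZ}, the obstruction is a single dominant random variable.

\begin{theorem}\label{T:necessity}
Let $X_N=J_N+u_1v_1^T$, with $\xi$ non-degenerate. Then $\mu_N$ converges to the uniform measure $\sigma$ on the unit circle almost surely if and only if \eqref{E:log} holds, and in probability if and only if \eqref{E:tail} holds.
\end{theorem}

\begin{proof}
Sufficiency follows from Theorem \ref{T:main} and Example \ref{Ex:jordan}. For necessity, let $N\ge4$ run through the powers of two. Put $Y_j=\log^+|\xi_{1j}|$ and $\kappa(t)=\PP(Y_1>t)$. Given $\epsilon>0$ and numbers $t_N\ge0$, let $F_N$ be the event that
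\begin{enumerate}[nosep,label=(\alph*)]
\item $Y_{j_0}>t_N+\epsilon N$ for some $j_0\in(N/4,N/2]$, and $Y_j\le t_N$ for all other $j\le N$;
\item $\max_{i\le N}|\xi'_{1i}|$ is attained at some $i_0\le N/4$.
\end{enumerate}
By independence and exchangeability,
\begin{equation}\label{E:FN}
\PP(F_N)\ge\frac N{16}\,\kappa(t_N+\epsilon N)\,(1-\kappa(t_N))^{N-1}.
\end{equation}

We claim that $\mu_N$ cannot converge to $\sigma$ along a sequence of $N$ for which $F_N$ occurs. The characteristic polynomial of $X_N$ is
$$\chi(z)=z^N-\sum_{k=0}^{N-1}c_kz^{N-1-k},\qquad c_k=\frac1N\sum_{i=1}^{N-k}\xi'_{1i}\,\xi_{1,i+k}.$$
Let $c_*$ be the largest modulus of a coefficient of $\chi$. On $F_N$, for large $N$,
$$c_*\ge|c_{j_0-i_0}|\ge\frac{|\xi'_{1i_0}\xi_{1j_0}|}{2N}.$$
For $k\ge N/2$, the variable $\xi_{1j_0}$ does not appear in $c_k$, so $|c_k|\le2Ne^{-\epsilon N}c_*$. With $\rho=e^{-2\epsilon}$, it follows that
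$$\max_{|z|=\rho}|\chi|\le2N(N+1)e^{-\epsilon N}c_*\le2N(N+1)e^{-\epsilon N}\max_{|z|=1}|\chi|.$$
By Jensen's formula, the left side is at least $\prod_j\max(\rho,|\lambda_j|)$. So there are points $z_N$ on the unit circle with
$$\int h(z_N,\lambda)\,d\mu_N(\lambda)\ge\epsilon-o(1),\qquad h(z,\lambda):=\log\frac{|z-\lambda|}{\max(\rho,|\lambda|)}.$$
We may assume that $z_N\to z$. For $|z|=1$, the function $h$ is upper semicontinuous and bounded above. If $\mu_N\to\sigma$, the upper limit of these integrals would be at most $\int h(z,\lambda)\,d\sigma(\lambda)=0$. This proves the claim.

\medskip

Suppose that \eqref{E:tail} fails. Let $t_N$ be the least $t\ge0$ with $\kappa(t)\le1/N$. Since $\limsup_{t\to\infty}t\kappa(t)>0$, we have $\limsup t_N/N>0$. Hence there is $\epsilon>0$ such that $t_{2N}>t_N+\epsilon N$ for infinitely many $N$. For these $N$ we have $\kappa(t_N+\epsilon N)>1/(2N)$, and \eqref{E:FN} gives $\PP(F_N)\ge1/(32e)$. If $\mu_N\to\sigma$ in probability, the convergence is almost sure along a subsequence of these $N$. With positive probability $F_N$ occurs infinitely often along that subsequence, which contradicts the claim. So there is no convergence in probability, and in particular no almost sure convergence.

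\medskip

It remains to treat the case where \eqref{E:tail} holds and \eqref{E:log} fails. Take $t_N=N$ and $\epsilon=1$. By \eqref{E:FN}, $\PP(F_N)\ge N\kappa(2N)/32$ for large $N$, and the sum of these numbers over powers of two diverges because $\E Y_1=\infty$. The events
$$F'_N=\{Y_j>2N\text{ for some }j\in(N/4,N/2]\}$$
are independent, contain $F_N$, and have probability at most $N\kappa(2N)/4$. So $\PP(F_N\cap F_{N'})\le64\,\PP(F_N)\PP(F_{N'})$ for large $N\ne N'$. By the Kochen--Stone lemma \cite{KS}, infinitely many $F_N$ occur with probability at least $1/64$. By the claim, almost sure convergence fails.
\end{proof}

\section{Special cases}\label{S:special}

In this section $\xi$ is non-degenerate, $\E|\xi|^2<\infty$ and $r_N=o(N)$. When $r_N$ is bounded, the moment assumption can be replaced by \eqref{E:log}. By Theorem \ref{T:main}, finding the limit of $\mu_N$ is now a deterministic problem.

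\subsection{The Brown measure}

Suppose that $\sup_N\|A_N\|<\infty$ and that $A_N$ converges in $*$-moments, that is, the normalized trace of every word in $A_N,A_N^*$ has a limit. Then for each $z$, the empirical distribution of the singular values of $A_N-z$ converges to a measure $\vartheta_z$. By a theorem of Brown \cite{Br}, the function $U(z)=\int\log s\,d\vartheta_z(s)$ is the potential of a compactly supported probability measure $\beta$, called the Brown measure.

\begin{corollary}\label{C:brown}
Let $A_N$ be as above and suppose that $r_N\log(1/\delta_N)=o(N)$. The following are equivalent.
\begin{enumerate}[nosep,label=(\roman*)]
\item $\mu_N\to\beta$ almost surely.
\item There are matrices $E_N$ with $\rank E_N\le r_N$ and $\sup_N\|E_N\|<\infty$ such that the eigenvalue distribution of $A_N+E_N$ converges to $\beta$.
\end{enumerate}
Moreover, there is a sequence $r_N^0=o(N)$, depending only on $(A_N)$, such that (i) and (ii) hold whenever $r_N\ge r_N^0$.
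\end{corollary}

\begin{proof}
If (i) holds, then $\nu_N\to\beta$ by Theorem \ref{T:main}. The same theorem then gives (i) when $\xi$ is a uniform sign. In that case $\|\sum_iu_iv_i^T\|$ is almost surely bounded, since an $N\times N$ matrix of independent signs has norm $O(\sqrt N)$ outside an event of exponentially small probability. Almost every realization therefore gives (ii).

\medskip

For the rest, fix $R>\sup_N\|A_N\|+1$ such that $\beta$ is supported inside $\D_R$. For $\epsilon\in(0,1)$,
$$V_N(z)\le\frac1N\sum_{j=1}^N\log(s_j(A_N-z)+\epsilon)+\frac{r_N}N\log\frac1\epsilon.$$
So $\limsup V_N\le U$ everywhere, and $\int_{\D_R}(V_N-U)^+d\mathfrak m\to0$ by dominated convergence. To prove (i), it is therefore enough to show that
\begin{equation}\label{E:brown}
\int_{\D_R}(U-V_N)^+\,d\mathfrak m\to0.
\end{equation}
If (ii) holds, then \eqref{E:extremal} gives $V_N\ge\frac1N\log|\det(A_N+E_N-z)|-o(1)$, and \eqref{E:brown} follows from Lemma \ref{L:pot}.

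\medskip

To find $r_N^0$, define on $\D_R$
$$h_{N,k}(z)=\log(2R)+\frac1N\sum_{j>k}\log\frac{s_j(A_N-z)}{2R}.$$
This is nondecreasing in $k$, and $V_N\ge h_{N,r_N}-o(1)$ uniformly. Fix $\alpha\in(0,1)$ and a point $z$ with $U(z)>-\infty$. There is $t\in(0,1)$ with $\vartheta_z([0,t])<\alpha$. Hence
$$\liminf_{N\to\infty}h_{N,\lceil\alpha N\rceil}(z)\ge\int\log\max(s,t)\,d\vartheta_z(s)\ge U(z).$$
The functions $h_{N,k}$ lie between $h_{N,0}=\frac1N\log|\det(A_N-z)|$ and $\log(2R)$, so they are bounded in $L^2(\D_R)$. Thus $\int_{\D_R}(U-h_{N,\lceil\alpha N\rceil})^+d\mathfrak m\to0$ for each $\alpha$. The same holds with $\alpha=\alpha_N$ if $\alpha_N\to0$ slowly enough. Then \eqref{E:brown} holds whenever $r_N\ge r_N^0:=\lceil\alpha_NN\rceil$.
\end{proof}

\subsection{Banded Toeplitz matrices}

Let $a(\zeta)=\sum_{l=-p}^qa_l\zeta^l$, where $p\ge0$, $q\ge1$, $a_q\ne0$, and $a_{-p}\ne0$ if $p\ge1$. Let $T_N=(a_{j-i})_{i,j\le N}$. Up to transposition, this covers all banded Toeplitz matrices with non-constant symbol. Let $\zeta_1,\dots,\zeta_{p+q}$ be the roots of $\zeta^p(a(\zeta)-z)$ in order of increasing modulus, and put
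$$g_l(z)=\log|a_q|+\sum_{j>p+l}\log|\zeta_j|,\qquad-p\le l\le q.$$
Let $\Sigma=\{z:|\zeta_p|=|\zeta_{p+1}|\}$ if $p\ge1$, and $\Sigma=\{a_0\}$ if $p=0$. It is classical (\cite{SS}; see \cite{BG}, Chapter 11) that $\Sigma$ has area zero and that
\begin{equation}\label{E:SS}
\frac1N\log|\det(T_N-z)|\to g_0(z)\qquad\text{for }z\notin\Sigma.
\end{equation}

\begin{corollary}\label{C:toeplitz}
Let $A_N=T_N$. Suppose that $r_N\to r\in\{1,2,\dots,\infty\}$ and that $\gamma_N:=\frac1N\log(1/\delta_N)\to\gamma\in[0,\infty)$. Then almost surely $\mu_N\to\frac1{2\pi}\Delta V$, where
$$V(z)=\max\big\{g_l(z)-\gamma|l|:\ -p\le l\le q,\ |l|\le r\big\}.$$
\end{corollary}

\begin{proof}
By Theorem \ref{T:main} and Lemma \ref{L:pot}, it is enough to show that $V_N\to V$ almost everywhere. Fix $z\notin\Sigma$ such that the roots $\zeta_j$ are distinct, nonzero and off the unit circle. Let $l$ attain the maximum defining $V(z)$, with $|l|$ as small as possible. Reversing the order of the coordinates replaces $a(\zeta)$ by $a(1/\zeta)$ and $g_l$ by $g_{-l}$, so we may assume that $l\ge0$. Note that $g_j-g_{j-1}=-\log|\zeta_{p+j}|$. In particular, $|\zeta_{p+l}|<e^{-\gamma}\le1$ if $l>0$.

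\medskip

We begin with the lower bound. For $1\le j\le l$, consider the sequences $x_i=\sum_{n\le p+j}c_n\zeta_n^i$ with $x_i=0$ for $-p<i\le0$. They form a space of dimension at least $j$. Let $x=(x_1,\dots,x_N)^T$. Only the last $q$ entries of $(T_N-z)x$ can be nonzero, and they are $O(|c||\zeta_{p+j}|^N)$. Also $|c|=O(|x|)$, because the Vandermonde matrix of the $\zeta_n$ is invertible. Hence $s_j(T_N-z)=O(|\zeta_{p+j}|^N)$. With \eqref{E:SS} this gives
$$V_N(z)\ge\frac1NL_l(T_N-z)\ge g_0-l\gamma-\sum_{j=1}^l\log|\zeta_{p+j}|-o(1)=V(z)-o(1).$$

For the upper bound, let
$$I(t)=\frac1{2\pi}\int_0^{2\pi}\log|a(e^{t+i\theta})-z|\,d\theta.$$
By Jensen's formula, $I$ is continuous, and $I(t)=g_l+lt$ when $|\zeta_{p+l}|\le e^t\le|\zeta_{p+l+1}|$. Here $|\zeta_0|=0$ and $|\zeta_{p+q+1}|=\infty$.

Suppose that $e^t$ is not the modulus of a root, and let $\Gamma=\operatorname{diag}(e^t,\dots,e^{Nt})$. Then $\Gamma^{-1}(T_N-z)\Gamma$ is the Toeplitz matrix with symbol $a(e^t\zeta)-z$. It has bounded norm, and it differs in rank at most $p+q$ from the circulant with the same symbol. The singular values of this circulant are bounded above and away from zero, and their product is $e^{NI(t)+o(N)}$. By interlacing,
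$$\|{\wedge}^{N-k}\big(\Gamma^{-1}(T_N-z)\Gamma\big)\|\le e^{NI(t)+o(N)}$$
uniformly in $k\le r_N$. Since $\|{\wedge}^{N-k}\Gamma\|\,\|{\wedge}^{N-k}\Gamma^{-1}\|\le e^{kN|t|}$, we obtain
$$V_N(z)\le I(t)+r_N(|t|-\gamma_N)^++o(1).$$
If $r$ is finite, it follows by continuity in $t$ that
\begin{equation}\label{E:toep}
\limsup_{N\to\infty}V_N(z)\le I(t)+r(|t|-\gamma)^+
\end{equation}
for all real $t$. If $r=\infty$, we get $\limsup V_N(z)\le I(t)$ for $t=0$ and for $|t|<\gamma$, hence for $|t|\le\gamma$. So \eqref{E:toep} holds in this case too, with the convention $\infty\cdot0=0$.

\medskip

It remains to choose $t$. If $l=0$, maximality gives $|\zeta_p|\le e^\gamma$ and $|\zeta_{p+1}|\ge e^{-\gamma}$. So there is $t\in[-\gamma,\gamma]$ with $I(t)=g_0=V(z)$. If $l>0$, take $t=\min(-\gamma,\log|\zeta_{p+l+1}|)$, so that $I(t)=g_l+lt$. If $t<-\gamma$, then $g_{l+1}-\gamma(l+1)>g_l-\gamma l$, which forces $l=r$. Whether $t=-\gamma$ or $t<-\gamma$, the right side of \eqref{E:toep} equals $g_l-\gamma l=V(z)$.
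\end{proof}

\begin{remark}
Suppose that $r\ge\max(p,q)$. If $\gamma=0$, then $V(z)=I(0)$, and the limit is the image of $\sigma$ under $a$. So a bounded number of random vectors produces the same limit as the full rank noise of \cite{BPZ2,SV}. If $\gamma>0$, the limit is supported in the union of $\Sigma$ and the two curves $a(\{|\zeta|=e^{\pm\gamma}\})$, which are the curves used in \cite{RT} to describe the pseudospectrum.

For smaller $r$, the limit can also charge the sets $\{|\zeta_{p\pm r}|=|\zeta_{p\pm r+1}|\}$ studied by Duits and Kuijlaars \cite{DK}. For example, if $a(\zeta)=\zeta^2$, $r=1$ and $\gamma=0$, then $V(z)=\max(\log|z|,\frac12\log|z|)$. Half of the eigenvalues move to the unit circle, and half remain near the origin.
\end{remark}

\end{document}
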